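\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\Gamma}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\FSC}{\mathsf{FSC}}
\newcommand{\ff}{\mathbf{f}_0}

\begin{document}

\title{Non-bipartite dimers on tori and Klein bottles}
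\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the dimer model with arbitrary positive weights on a connected doubly periodic planar graph, each edge of which belongs to some periodic perfect matching. We show that either the graph becomes bipartite when certain finite odd subgraphs are contracted, or its characteristic polynomial has at most one zero on the unit torus, this zero being a real positive node. This proves the conjecture of Kenyon, Sun and Wilson up to these exceptions, which cannot be avoided.

We deduce the asymptotic expansion, up to $o(1)$, of the logarithm of the partition function of any such graph on the Klein bottle. This was obtained by Cimasoni for bipartite graphs, and in general under a conjectural condition on the zeros. We remove the condition and determine all possible finite-size corrections. The condition turns out to fail for certain graphs, which give rise to a new universal correction, and to corrections of order $\sqrt n$ at the boundary of the liquid phase.
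\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background on the dimer model}

The \emph{dimer partition function} of a finite graph with positive edge weights $\nu$ is $Z=\sum_M\prod_{e\in M}\nu_e$, where $M$ runs over the perfect matchings. It is a Pfaffian if the graph is planar \cite{Kas}, and a combination of a few Pfaffians if it is drawn in the torus $\T^2$ or in the Klein bottle $\K$ \cite{Tes,CR,Cim09}. Throughout, graphs in these two surfaces have an even number of vertices, and their faces are discs.

Let $G\subset\T^2$ be such a graph and let $\cG$ be its lift to the plane. The partition functions of the large quotients $G_L=\cG/L$, with $L\subset\Z^2$ of finite index, are governed by the \emph{characteristic polynomial} $P(z,w)$, the determinant of a twisted Kasteleyn matrix. The free energy is
\[
\ff=\frac12\iint_{S^1\times S^1}\log P(z,w)\,\frac{dz}{2\pi iz}\frac{dw}{2\pi iw}\,,
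\]
and the correction to it depends on the zeros of $P$ on the unit torus $S^1\times S^1$. From now on, a \emph{zero} of $P$ means a zero on this torus. We call it \emph{real} if it lies in $\{\pm1\}^2$, and a \emph{node} if the Hessian of $P$ in angular coordinates is positive definite there.

For bipartite $G$, we have $P=|Q|^2$ on the unit torus, and $Q$ defines a Harnack curve by the work of Kenyon, Okounkov and Sheffield \cite{KOS,KO}. Building on this, Kenyon, Sun and Wilson \cite{KSW} found the finite-size corrections on the torus. For non-bipartite lattices, their result rests on the following conjecture \cite[Section~1.2]{KSW}: \emph{either $P$ has no zero, or its only zero is a real node}. This is known for the Fisher graphs of ferromagnetic Ising models \cite{Li,CDC}, and some small fundamental domains have been analysed by direct computation \cite{NO,Shou}. Other aspects of non-bipartite spectral curves are studied in \cite{dTR,Bos}. To our knowledge, the general case has remained open.

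The Klein bottle was treated by Cimasoni \cite{Cim}. Given $\G\subset\K$, let $\G_{mn}$ be made of $m$ rows and $n$ columns of copies of $\G$, and let $Z_{mn}$ be its partition function. For $n$ odd, $\G_{mn}$ lies in the Klein bottle. Cimasoni expresses $Z_{mn}$ through the polynomial $P$ of the toric graph $\widetilde\G=\G_{12}$ and a second polynomial $R(z,\pm1)$ attached to $\G$. He derives the expansion of $\log Z_{mn}$ for bipartite graphs and for the Ising model. For other graphs, his expansion \cite[Theorem~4.3]{Cim} is conditional on a second conjecture \cite[Section~4.1]{Cim}: \emph{every zero of $P$ is a node of the form $(-1,w_0)$}. Even then, it contains coefficients whose possible values are not fully determined.

The purpose of this article is to settle both conjectures and to give the complete list of corrections on the Klein bottle.

\subsection{Results on the characteristic polynomial}

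A subset of $\cG$ is \emph{periodic} if it is invariant under a finite-index subgroup of $\Z^2$. We call a graph in $\T^2$ or $\K$ \emph{admissible} if each edge of its lift $\cG$ belongs to a periodic perfect matching. This corresponds to the standing assumption of \cite{KSW} that all edges occur with positive probability. For the computation of partition functions, it only leaves out one-dimensional models (Remarks~\ref{rem:final}).

\begin{definition}
A \emph{barrier} is a set $X$ of vertices of $\cG$, invariant under a finite-index subgroup $L\subset\Z^2$, such that all components of $\cG-X$ are finite of odd order and form exactly $|X/L|$ orbits under $L$. An admissible graph is \emph{essentially bipartite} if its lift has a barrier.
\end{definition}

The term comes from matching theory \cite{LP}, and the notion does not involve the weights. A periodic perfect matching joins each component of $\cG-X$ to $X$ by exactly one edge, and this uses up all of $X$. By admissibility, no edge has both ends in $X$. Contracting the components therefore gives a bipartite graph, which carries an equivalent dimer model.

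We need names for two degenerate types of zeros. A zero is a \emph{double node} if the leading Taylor term of $P$ is the square of a positive definite quadratic form. It is a \emph{tacnode} if, in suitable linear angular coordinates, $P=\alpha r^2+\beta s^4$ up to terms of higher weight, where $\alpha,\beta>0$ and $r,s$ have weights $2,1$.

\begin{theorem}\label{thm:zeros}
Let $G\subset\T^2$ be an admissible weighted graph. Then $P\ge0$ on the unit torus, and its zeros are as follows.
\begin{enumerate}[(a)]
\item If $G$ is not essentially bipartite, then either $P$ has no zero, or it has exactly one, which is a real node.
\item If $G$ is essentially bipartite, then $P$ has no zero; or two nodes with proportional Hessians, which are both real or complex conjugate; or a single real zero, which is a double node or a tacnode.
\end{enumerate}
\end{theorem}

Part (a) is the conjecture of Kenyon, Sun and Wilson. It applies for instance to the triangular lattice and to cubic Fisher graphs, with arbitrary positive weights of arbitrary period. It becomes false if the word ``essentially'' is omitted. See Examples~\ref{ex:torus} for these claims, and Corollary~\ref{cor:torus} for the resulting unconditional expansion on the torus.

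The proof starts from a real solution $f$ of the Kasteleyn equation $Kf=0$. The current $K_{uv}f(u)f(v)$ is divergence free, so it has a potential $h$ on the faces. If the zeros of $P$ are not as conjectured, a theorem of Calabi on pairs of quadratic forms provides a solution for which $h$ is almost periodic. On a region where $h$ is minimal, a count of sign changes then produces a barrier.

Potentials of this kind, and maximum principles for them, are known for the Ising model \cite{Smi,Che} and for bipartite dimers \cite{KLRR,CLR}. Comparing sign changes with Euler's formula goes back to Cauchy's rigidity theorem.

\subsection{Results on the Klein bottle}

Let $\G\subset\K$ be admissible, with polynomials $P$ and $R$. We will see that at every node (resp.\ double node) $(z_0,w_0)$, the leading term of $P(z_0e^{ir},w_0e^{is})$ is a multiple of $\mu^2r^2+s^2$ (resp.\ of its square), with the same $\mu>0$ for all zeros. Set
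\[
\tau=i\mu\,\frac mn\,,\qquad
\varepsilon=\lim_{z\to i,\ |z|=1}\sgn\frac{R(z,1)}{R(z,-1)}\,,\qquad
C_\gamma=\frac1{4\sqrt{\pi\gamma}}\sum_{j\ge1}\frac{(-1)^{j+1}}{j^{3/2}}\,,
\]
where $\sgn u=u/|u|$. The limit $\varepsilon$ exists and equals $\pm1$ wherever it is used below. We write $\vartheta_{00}(\psi|\tau)=\sum_{j\in\Z}e^{\pi i(j^2\tau+2j\psi)}$ and $\vartheta_{01}(\psi|\tau)=\vartheta_{00}(\psi+\frac12|\tau)$, omitting $\psi$ when it is $0$, and $\eta$ for the Dedekind eta function.

\begin{theorem}\label{thm:Klein}
Let $\G\subset\K$ be an admissible weighted graph. As $m,n\to\infty$ with $n$ odd and $m/n$ bounded away from $0$ and $\infty$,
\[
\log Z_{mn}=mn\frac{\ff}2+\log\FSC+o(1)\,,
\]
where $\FSC$ is given by the following list. The list is exhaustive, and only its first two cases occur if $\G$ is not essentially bipartite.
\begin{enumerate}
\item If $P$ has no zero, then $\FSC=1$ for $\varepsilon=1$, and $\FSC=2$ for $\varepsilon=-1$.
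\item If $P$ has a single node, at $(-1,\pm1)$, then
\[
\FSC=\Big(\frac{\vartheta_{00}(\tau)}{\eta(\tau)}\Big)^{1/2}+\Big(\frac{\vartheta_{01}(\tau)}{2\eta(\tau)}\Big)^{1/2}.
\]
\item If $P$ has two non-real nodes $(-1,e^{\pm2\pi i\psi})$, then
\[
\FSC=\frac{\vartheta_{00}(m\psi|\tau)+\vartheta_{01}(m\psi|\tau)}{\eta(\tau)}\,.
\]
\item If $P$ has two non-real nodes $(-e^{\pm2\pi i\phi},w_0)$ with $w_0\in\{\pm1\}$, or a double node at $(1,w_0)$, in which case we put $\phi=\frac12$, then
\[
\FSC=\frac1{\eta(\tau)}\sum_{j\in\Z}e^{\pi i\tau(j+n\phi)^2}.
\]
\item If $P$ has the two nodes $(-1,1)$ and $(-1,-1)$, then $\FSC=(2\vartheta_{00}(\tau)\vartheta_{01}(\tau))^{1/2}/\eta(\tau)$ for $m$ odd, while $\FSC$ is as in the next case for $m$ even.
\item If $P$ has a double node at $(-1,\pm1)$, then
\[
\FSC=\frac{\vartheta_{00}(\tau)}{\eta(\tau)}\ \text{ for }\varepsilon=1\,,\qquad
\FSC=\frac{\vartheta_{00}(\tau)+\vartheta_{01}(\tau)}{\eta(\tau)}\ \text{ for }\varepsilon=-1\,.
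\]
\item If $P$ has a tacnode $(-1,w_0)$ with $P(-e^{ir},w_0)\sim\alpha r^2$ and $P(-1,w_0e^{is})\sim\alpha\gamma^2s^4$, where $\gamma>0$, then $\FSC=(1+2^{-1/2})\exp(C_\gamma\, m/\sqrt n)$.
\item If $P$ has a tacnode $(z_0,w_0)$ with $P(z_0,w_0e^{is})\sim\alpha s^2$ and $P(z_0e^{ir},w_0)\sim\alpha\gamma^2r^4$, where $\gamma>0$, then $\FSC=\exp(C_\gamma\, n/\sqrt m)$.
\end{enumerate}
\end{theorem}

The expressions in (1), (2), (3), (5) and (6) were found in \cite{Cim} for bipartite graphs, for the ferromagnetic Ising model or for particular lattices. The point here is that they hold for all graphs. In particular, every graph that is not essentially bipartite has the same corrections as the Ising model.

Cimasoni's conjecture thus holds for these graphs. It fails in general: case (4) occurs for the uniform hexagonal lattice, suitably embedded in $\K$ (Example~\ref{ex:hex}). Cases (7) and (8) lie on the boundary of the liquid phase, which \cite[Theorem~1.2]{Cim} does not cover even for bipartite graphs. Anisotropic finite-size scaling at such transitions was observed by Bhattacharjee and Nagle \cite{BN}.

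\subsection{Further directions}

On the torus, we do not compute the correction at a tacnode, where the position of $L$ relative to the degenerate direction of $P$ comes into play. Nor do we study the non-bipartite spectral curve away from the unit torus.

\subsection*{Organisation of the article}

Section~\ref{sec:curve} contains the proof of Theorem~\ref{thm:zeros}. In Section~\ref{sec:Klein}, we recall the exact formulas of \cite{Cim} and locate the zeros of $P$ for graphs in the Klein bottle. Section~\ref{sec:as} is devoted to the asymptotics and to the proof of Theorem~\ref{thm:Klein}.

\section{The characteristic polynomial of a non-bipartite graph}\label{sec:curve}

In this section, $G\subset\T^2$ is an admissible weighted graph. After fixing notation in Section~\ref{sub:setup}, we show in Sections~\ref{sub:flux}--\ref{sub:barrier} that any failure of the conjecture produces a barrier. Graphs with a barrier are studied in Sections~\ref{sub:bip} and~\ref{sub:sign}.

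\subsection{The general setup}\label{sub:setup}

The lift $\cG$ is connected and has bounded faces. Fix a $\Z^2$-invariant Kasteleyn orientation: the boundary of each face has an odd number of clockwise edges, that is, of edges having the face on their right. For an oriented edge $e=(u,v)$, let $K_e=\nu_e$ if $e$ agrees with this orientation and $K_e=-\nu_e$ otherwise. Put $(Kf)(u)=\sum_{e=(u,v)}K_ef(v)$.

Choose a set $V_0$ of representatives of the vertices modulo $\Z^2$. For $u\in V_0+x$ and $v\in V_0+y$, set $d(u,v)=y-x$. Given $\theta\in(\R/2\pi\Z)^2$, we call a function \emph{$\theta$-periodic} if translation by $x\in\Z^2$ multiplies it by $e^{i\theta\cdot x}$. On such functions, $K$ acts by an anti-Hermitian matrix $K(\theta)$ indexed by $V_0$, to which an edge $e$ contributes $K_ee^{i\theta\cdot d(e)}$. We write $K(\theta)$ and $K(z,w)$ interchangeably, with $(z,w)=(e^{i\theta_1},e^{i\theta_2})$. The function $P(\theta)=\det K(\theta)$ is real and even.

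We use two classical facts. First, the polynomial $P_L$ of $G_L$ satisfies
\begin{equation}\label{eq:prod}
P_L(\theta')=\prod_{\theta\mapsto\theta'}P(\theta)\,,
\end{equation}
where $\theta\mapsto\theta'$ is the restriction of characters from $\Z^2$ to $L$ \cite{KOS,KSW}.

Secondly, let $M_0$ be a perfect matching of $G$. At a real point, $K(\theta)$ is real and skew-symmetric. Up to a global sign, a matching $M$ appears in $\Pf K(\theta)$ with the sign $(-1)^{q([M+M_0])}$. As $\theta$ runs over the four real points, $q$ runs over the four quadratic forms on $H_1(\T^2;\Z/2\Z)$ refining the intersection form \cite{Tes,CR}. Hence, if $Z_\alpha$ is the total weight of the matchings with $[M+M_0]=\alpha$, the four Pfaffians are the numbers $\pm(Z-2Z_\alpha)$. We denote their product by
\[
\sigma(G)=\prod_{z,w=\pm1}\Pf K(z,w)\,.
\]
Its sign is analogous to Kitaev's Pfaffian invariant \cite{Kit}.

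We will repeatedly determine signs as follows. Two polynomials in the weights with the same square agree up to a constant sign. This sign can be read off at the \emph{trivial weights}, equal to $1$ on $M_0$ and to $0$ elsewhere, for which $P\equiv1$ and $\sigma=1$. For example,
\begin{equation}\label{eq:sigma}
\sigma(G)=-\prod_\alpha(Z-2Z_\alpha)\,.
\end{equation}

\subsection{Solutions with vanishing flux}\label{sub:flux}

Let $W_\theta\simeq\ker K(\theta)$ be the space of $\theta$-periodic solutions of $Kf=0$. Let $W=\bigoplus_\theta W_\theta$ be the space of their finite sums, and $W_\R$ the subspace of real-valued functions, so that $W=W_\R\otimes\C$. The \emph{flux} of $f\in W$ is
\[
J(f)=\operatorname*{mean}_{x\in\Z^2}\ \sum_{e=(u,v),\ u\in V_0}K_e\,\overline{f(u+x)}\,f(v+x)\,d(e)\ \in\R^2\,.
\]
Since $K_e\,d(e)$ is unchanged when $e$ is reversed, $J$ is the Hermitian extension of a pair of real quadratic forms on $W_\R$. The spaces $W_\theta$ are mutually orthogonal for $J$. Writing $H(\theta)=-iK(\theta)$, we have
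\begin{equation}\label{eq:HF}
y\cdot J(F)=\langle F,\partial_yH(\theta)F\rangle\qquad(F\in W_\theta,\ y\in\R^2)\,.
\end{equation}

\begin{proposition}\label{prop:flux}
Suppose that $J(f)\neq0$ for all non-zero $f\in W_\R$. Then either $P$ has no zero, or it has a single zero, which is real and has a definite Hessian.
\end{proposition}

\begin{proof}
Assume that $P$ has a zero. Then the set $\mathcal J=\{J(F):F\in W_\theta\text{ for some }\theta,\ \|F\|=1\}$ is compact and non-empty.

We claim that its convex hull contains $0$. Otherwise, some $y\in\Z^2$ satisfies $y\cdot J>0$ on $\mathcal J$. Fix a zero $\theta_0$. By Rellich's theorem, the eigenvalues and eigenvectors of the Hermitian matrices $H(\theta_0+ty)$ can be chosen analytic in $t\in\R$. By \eqref{eq:HF}, each eigenvalue has a positive derivative whenever it vanishes, so it vanishes at most once. But $H(\theta_0+ty)$ is singular for all $t\in2\pi\Z$, a contradiction.

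By the claim, there is a finite-dimensional subspace of $W_\R$ on which none of the forms $y\cdot J$ is definite. Now, Calabi's theorem \cite{Cal} states that if two quadratic forms on $\R^k$, $k\ge3$, have no common non-trivial zero, then some linear combination of them is definite. If $\dim W_\R\ge3$, we can enlarge our subspace to dimension at least $3$ and contradict the hypothesis. Hence $\dim W_\R\le2$.

Kernels at real points have even dimension, and $W_{-\theta}=\overline{W_\theta}$. This leaves two possibilities. In the first, there are two non-real zeros $\pm\theta$, and $W_\theta$ is spanned by a unit vector $F$. Then $\mathcal J=\{J(F)\}$, so $J(F)=0$ and $J(\re F)=\frac12J(F)=0$, which is excluded.

In the second, there is a single zero $\theta_0$, which is real, and $W_\R$ is a plane on which no form $y\cdot J$ is definite. Suppose that $y\cdot J$ is positive semidefinite for some $y\ne0$, and complete $y$ to a basis $(y,y')$. On the null space of $y\cdot J$, the form $y'\cdot J$ has no non-trivial zero, so we may assume it is positive definite there. Then $(y+\delta y')\cdot J$ is positive definite for small $\delta>0$, which is impossible. Thus $\det(y\cdot J)<0$ for all $y\neq0$. Finally, \eqref{eq:HF} and the Schur complement formula give $P(\theta_0+y)=c\det(y\cdot J)+O(|y|^3)$ with $c\neq0$.
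\end{proof}

\subsection{Potentials and plateaus}\label{sub:plateau}

Let $f$ be a real solution of $Kf=0$. Its \emph{current} $j(e)=K_ef(u)f(v)$, for $e=(u,v)$, changes sign when $e$ is reversed, and its sum over the edges leaving $u$ is $f(u)(Kf)(u)=0$. Hence there is a function $h$ on the faces, the \emph{potential}, with
\[
h(\text{right of }e)-h(\text{left of }e)=j(e)\,.
\]
Write $\cG_f$ for the subgraph induced by the support of $f$, isolated vertices included. Its edges are exactly those with non-zero current.

\begin{definition}
A \emph{plateau} of a non-zero real solution $f$ is a component $\Sigma$ of $\R^2\setminus\cG_f$ with the following two properties.
\begin{enumerate}[(i)]
\item Every edge on the boundary of $\Sigma$, directed along the current, has $\Sigma$ on its left and not on its right.
\item Some subgroup $L\subset\Z^2$, of any rank, preserves $\Sigma$ and has finitely many orbits on the vertices, open edges and faces contained in $\Sigma$.
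\end{enumerate}
\end{definition}

If $h$ is periodic, any region where it is minimal is a plateau. In general $h$ need not attain its infimum, and we let $f$ vary in a family.

A \emph{family} consists of a closed subgroup $\Omega\subset(S^1)^k$, a homomorphism $\lambda\colon\Z^2\to\Omega$, and non-zero real solutions $f_\omega$ with potentials $h_\omega$, for $\omega\in\Omega$. We require that $f_\omega(v)$ and $h_\omega(\varphi)$ be trigonometric polynomials in $\omega$ for each vertex $v$ and face $\varphi$, and that
\[
f_\omega(v+x)=f_{\lambda(x)\omega}(v)\,,\qquad h_\omega(\varphi+x)=h_{\lambda(x)\omega}(\varphi)\qquad(x\in\Z^2)\,.
\]

\begin{lemma}\label{lem:family}
Every non-zero $f\in W_\R$ with $J(f)=0$ belongs to a family.
\end{lemma}

\begin{proof}
Write $f=\sum_{l=1}^k\re F_l$ with $F_l\in W_{\theta^l}$. The current of $f$ is a finite sum of $\theta$-periodic currents $j^\theta$, with $\theta$ of the form $\pm\theta^l\pm\theta^{l'}$, and each of them is divergence free.

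The current $j^0$ is a real $1$-cycle on $G$, whose class in $H_1(\T^2;\R)=\R^2$ is $\frac12J(f)=0$. So it has a $\Z^2$-invariant potential. For $\theta\neq0$, let $h^\theta$ be a potential of $j^\theta$. Then $c(x)=h^\theta(\varphi+x)-e^{i\theta\cdot x}h^\theta(\varphi)$ does not depend on $\varphi$. Computing $c(x+y)$ in two ways gives $c(x)(1-e^{i\theta\cdot y})=c(y)(1-e^{i\theta\cdot x})$. Thus $c(x)$ is a constant multiple of $1-e^{i\theta\cdot x}$, and $h^\theta$ becomes $\theta$-periodic after a constant is subtracted.

Let $h$ be the real part of the sum of these potentials. Set $\lambda(x)=(e^{i\theta^l\cdot x})_l$ and let $\Omega$ be the closure of $\lambda(\Z^2)$. Then $f(v+x)$ and $h(\varphi+x)$ are trigonometric polynomials in $\lambda(x)$. Their values at $\omega\in\Omega$ define $f_\omega(v)$ and $h_\omega(\varphi)$. The required identities follow by density. If $f_\omega$ were zero, so would be all $f_{\lambda(x)\omega}$, and hence $f$.
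\end{proof}

\begin{lemma}\label{lem:plateau}
In every family, some $f_\omega$ has a plateau.
\end{lemma}

\begin{proof}
As $\Omega$ is compact and $G$ is finite, $h_\omega(\varphi)$ attains a minimum $h_{\min}$ over all $\omega$ and $\varphi$. The group $\Omega$ is cut out by characters, so the sets
\[
Y_\varphi=\{\omega\in\Omega:h_\omega(\varphi)=h_{\min}\}
\]
are real algebraic. They satisfy $Y_{\varphi+x}=\lambda(x)^{-1}Y_\varphi$. Among the irreducible components of all the non-empty $Y_\varphi$, choose one of maximal dimension and call it $Y$. Let $L_0=\{x\in\Z^2:\lambda(x)Y=Y\}$.

Proper algebraic subsets of $Y$ have smaller dimension \cite{BCR}, so countably many of them cannot cover $Y$. We may therefore choose $\omega\in Y$ such that any of the functions $f_{\bullet}(v)$ and $h_\bullet(\varphi)-h_{\min}$ that vanishes at $\omega$ vanishes on all of $Y$. Then the support of $f=f_\omega$ is $L_0$-invariant, and so is the non-empty set
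\[
S=\{\varphi:h_\omega(\varphi)=h_{\min}\}=\{\varphi:Y\subset Y_\varphi\}\,.
\]
If $\varphi+x\in S$, then $\lambda(x)Y\subset Y_\varphi$. By maximality of the dimension, $\lambda(x)Y$ is one of the finitely many components of $Y_\varphi$. This component determines $x$ modulo $L_0$, so $S/L_0$ is finite.

Let $\Sigma$ be a component of $\R^2\setminus\cG_f$ containing a face of $S$. Edges in $\Sigma$ carry no current, so all faces in $\Sigma$ belong to $S$. Since $L_0$ permutes the components of $\R^2\setminus\cG_f$, property (ii) holds for the stabiliser $L$ of $\Sigma$ in $L_0$. Across a boundary edge of $\Sigma$, the potential changes, so it increases. This gives (i).
\end{proof}

\subsection{From plateaus to barriers}\label{sub:barrier}

We now come to the combinatorial core of the proof.

\begin{proposition}\label{prop:barrier}
Let $\Sigma$ be a plateau, and let $X$ be the set of vertices in $\Sigma$ having a neighbour outside $\Sigma$. Then $L$ has rank $2$, all components of $\R^2\setminus\Sigma$ are bounded, and $X$ is a barrier.
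\end{proposition}

\begin{proof}
By admissibility, we can replace $L$ by a subgroup of finite index so that every edge of $\cG$ lies in an $L$-invariant perfect matching. The function $f$ vanishes at the vertices in $\Sigma$, and does not vanish at the vertices on its boundary. Call \emph{spokes} the edges from $X$ to vertices outside $\Sigma$. Let $N_X$ and $N_s$ be the numbers of $L$-orbits of vertices of $X$ and of spokes.

Flip the orientations of the edges around every vertex where $f<0$. The result is still a Kasteleyn orientation, possibly not periodic, and we use it throughout the proof. The edges of $\cG_f$ now follow the current. A spoke $e=(u,v)$ with $u\in X$ points away from $u$ if and only if $K_ef(v)>0$.

\smallskip
\emph{Step 1: holes.} A \emph{hole} is a bounded component of $\R^2\setminus\Sigma$. It is a finite connected subcomplex of the plane with connected complement, so its Euler characteristic is $1$. Each edge of a hole is clockwise for exactly one adjacent face of the hole, counted with multiplicity. This is clear if both its sides lie in the hole, and follows from (i) otherwise. By the Kasteleyn condition, the numbers of edges and faces of the hole have the same parity. Thus \emph{every hole has an odd number of vertices}.

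Let $N_h$ be the number of $L$-orbits of holes. The union $\widehat\Sigma$ of $\Sigma$ and its holes is open, connected and simply connected. So $\widehat\Sigma/L$ is an aspherical surface with fundamental group $L$, and
\begin{equation}\label{eq:chi}
\chi(\Sigma/L)+N_h=\chi(\widehat\Sigma/L)=\delta\,,
\end{equation}
where $\delta=1$ if $L=0$ and $\delta=0$ otherwise. For all open surfaces considered here, the Euler characteristic $\chi$ is the alternating count of the open cells they contain.

\smallskip
\emph{Step 2: rooms.} Remove $X$ and the spokes from $\Sigma$, and call the components of what remains \emph{rooms}. A \emph{corner} is the sector at a vertex $u\in X$ between two consecutive spokes. Each corner lies in one room. Call a corner \emph{constant} if its two spokes both point away from $u$, or both towards $u$. The equation $(Kf)(u)=0$ says that the non-zero numbers $K_ef(v)$ attached to the spokes at $u$ add up to $0$. Hence at least two corners at $u$ are not constant.

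Let $U$ be a bounded, simply connected room containing $V_U$ vertices, $E_U$ edges and $F_U$ faces, so that $V_U-E_U+F_U=1$. Let $n_U$ be the number of clockwise edge-sides on its boundary. Summing the Kasteleyn condition over the faces of $U$ gives $n_U+E_U\equiv F_U\pmod 2$, so $n_U+V_U$ is odd. By (i), the edges of $\cG_f$ do not contribute to $n_U$. The sides of spokes are paired by the corners, and a corner contributes an odd number to $n_U$ if and only if it is constant. Therefore, \emph{if $V_U$ is even, then $U$ has a constant corner}.

Consider the images of the rooms in $\R^2/L$. Those which are discs lift to bounded simply connected rooms. Let $N_{\rm even}$ and $N_{\rm odd}$ count these discs according to the parity of their number of vertices. A vertex of $X$ with $k$ spokes has at most $k-2$ constant corners. Counting constant corners over large boxes in $L$, we obtain
\[
N_{\rm even}\le N_s-2N_X\,.
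\]
The images which are not discs have $\chi\le0$, so
\[
\chi(\Sigma/L)\le N_X-N_s+N_{\rm even}+N_{\rm odd}\le N_{\rm odd}-N_X\,.
\]
Together with \eqref{eq:chi}, this gives
\begin{equation}\label{eq:Tutte}
N_{\rm odd}+N_h\ge N_X+\delta\,.
\end{equation}

\smallskip
\emph{Step 3: matchings.} Call \emph{odd sets} the vertex sets of the holes and of the rooms counted by $N_{\rm odd}$. They are finite, disjoint and of odd order. Every edge leaving an odd set ends in $X$. Indeed, a vertex in a room has all its neighbours in $\Sigma$, hence in that room or in $X$. An edge leaving a hole lies in $\Sigma$ and starts in the support of $f$, so its other end is in $\Sigma$, hence in $X$.

An $L$-invariant perfect matching must join every odd set to $X$, whence $N_{\rm odd}+N_h\le N_X$. By \eqref{eq:Tutte}, we have $\delta=0$ and equality holds. Thus, in any such matching, exactly one edge leaves each odd set, and these edges cover $X$. As every edge belongs to such a matching, all neighbours of $X$ lie in odd sets.

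The set $X$ is not empty. Otherwise $\Sigma$ would contain no vertex, since $\cG$ is connected. It would then contain no edge and be a single face, forcing $L=0$. So the union of $X$ and the odd sets is non-empty and closed under adjacency, and it contains all vertices of $\cG$. Since it is finite modulo $L$, the rank of $L$ is $2$. A non-compact surface has a free fundamental group, so $\widehat\Sigma/L$ is closed and $\widehat\Sigma=\R^2$.

Finally, each odd set is a union of components of $\cG-X$. Such a component is joined to $X$ by some edge. In an $L$-invariant matching containing this edge, no other edge leaves the odd set, so the component has odd order. An odd set cannot contain two odd components, since two edges of a matching would then leave it. Hence the odd sets are the components of $\cG-X$, and $X$ is a barrier.
\end{proof}

\subsection{The essentially bipartite case}\label{sub:bip}

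Suppose that $X$ is a $\Z^2$-invariant barrier. Contract each component $C$ of $\cG-X$ to a vertex, erasing its inner edges, and give an edge $e$ from $X$ to $v\in C$ the weight $\nu_eZ(C-v)$. This weight is positive by admissibility. We obtain a bipartite graph $G'\subset\T^2$ with connected lift, and $Z(G_L)=Z(G'_L)$ for every $L$.

\begin{lemma}\label{lem:contract}
There is a real Laurent polynomial $Q$ with $P(z,w)=Q(z,w)Q(z^{-1},w^{-1})$ and $\sigma(G)=\prod_{z,w=\pm1}Q(z,w)$. Up to a monomial factor and to the signs of $Q$, $z$ and $w$, it is the bipartite characteristic polynomial of $G'$. Its Newton polygon has positive area.
\end{lemma}

\begin{proof}
Averaging periodic matchings gives a fractional perfect matching of $G'$ that is positive on every edge. By the Birkhoff--von Neumann theorem, $G'$ has a perfect matching, hence so does $G$, and $K(z,w)$ is invertible at some real point. The Newton polygon of $G'$ is the image of the polytope of fractional perfect matchings under the map to homology. Our positive element can be perturbed along any cycle of $G'$, with alternating signs, and cycles span $H_1(\T^2;\R)$. So this polygon has positive area.

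Choose $V_0$ to be a union of components and of vertices of $X$; this affects neither $P$ nor $\sigma$. The restriction $K_C$ of $K$ to a component is a constant skew-symmetric matrix of odd size, so $\ker K_C\neq0$. The matrix $K(z,w)$ maps $\bigoplus_C\ker K_C$ to the functions on $X\cap V_0$, and is injective for some $(z,w)$. By the definition of a barrier, each $\ker K_C$ is therefore a line. Take a real orthonormal basis adapted to these lines, to their complements, and to $X$. In this basis,
\[
K(z,w)=\begin{pmatrix}0&0&-B(z^{-1},w^{-1})^T\\0&B_0&*\\B(z,w)&*&0\end{pmatrix},
\]
where $B$ is square and $B_0$ depends neither on $(z,w)$ nor on the weights of the edges at $X$. For the right choice of sign, $Q=\pm\Pf(B_0)\det B$ satisfies $P(z,w)=Q(z,w)Q(z^{-1},w^{-1})$, and $\Pf K=Q$ at the real points.

View $Q$ as a polynomial in the weights of the edges at $X$. Its monomials correspond to perfect matchings $M'$ of $G'$, and that of $M'$ carries the factor $z^{x_1}w^{x_2}$ with $x=\sum_{e\in M'}d(e)$, edges being oriented away from $X$. Its coefficient can be read off from $Q(1,1)=\Pf K(1,1)$. By Section~\ref{sub:setup}, it is $\pm\prod_CZ(C-v_C)$, where $v_C\in C$ is the end of the edge of $M'$ at $C$, and the sign is $(-1)^{x_1x_2}$ times the exponential of an affine function of $x$ modulo $2$. This is the expansion of the characteristic polynomial of $G'$ \cite[Proposition~3.1]{KOS}.
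\end{proof}

By \cite[Theorem~5.1]{KOS} and \cite{KO}, the curve $Q=0$ is a Harnack curve. Its only singularities are isolated real nodes, and $(z,w)\mapsto(\log|z|,\log|w|)$ is a local diffeomorphism at its non-real points \cite{Mik,MR}. It meets the unit torus in no point, in two conjugate non-real points, or in one real point; see also \cite[Section~1.2]{KSW}. So if $|Q|^2$ has zeros, we are in one of three situations.
\begin{enumerate}[(H1)]
\item There are two non-real zeros. At each, the differential of $Q\colon S^1\times S^1\to\C$ is invertible, so they are nodes of $|Q|^2$.
\item There is one real zero, a singular point of the curve. It is a double node of $|Q|^2$.
\item There is one real zero, a smooth point of the curve. It is a tacnode of $|Q|^2$.
\end{enumerate}
To justify the last assertion, write the curve locally as $t_1=g(t_2)$, where $t_1,t_2$ are real linear combinations of logarithmic coordinates and $g(0)=g'(0)=0$. If $g''(0)$ vanished, $g'$ would take real values at non-real points, contradicting the local diffeomorphism property. Now substitute $(t_1,t_2)=(ir,is)$.

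\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
Suppose that $G$ is not essentially bipartite. By Lemmas~\ref{lem:family} and~\ref{lem:plateau} and Proposition~\ref{prop:barrier}, the hypothesis of Proposition~\ref{prop:flux} holds. So $P$ has at most one zero, which is real with definite Hessian. Then $P$ has constant sign, and it is non-negative because it is the square of a Pfaffian at the real points. This proves (a).

Suppose now that there is a barrier, invariant under $L$. By Lemma~\ref{lem:contract} applied to $G_L$, we have $P_L=|Q|^2$ with $Q$ as above. By \eqref{eq:prod}, $P$ has finitely many zeros. Hence it has constant sign and vanishes to order at least $2$ at each zero. Moreover, the leading term of $P_L$ at a zero is the product of the leading terms of $P$ at its preimages. We use this together with the invariance of $P$ under conjugation.

In case (H1), each zero of $P_L$ comes from exactly one zero of $P$, and these are two conjugate non-real points with the same definite Hessian. In case (H3), there is exactly one zero, necessarily real, near which $P$ and $P_L$ differ by a non-vanishing factor. In case (H2), the leading term of $P_L$ is $q^2$ with $q$ definite, hence irreducible over $\R$. Either $P$ has a single zero, which is real, with leading term proportional to $q^2$, or it has two zeros, both real or conjugate, with leading terms proportional to $q$. In all cases there are at most two zeros, and $P\ge0$ follows as before.
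\end{proof}

\begin{examples}\label{ex:torus}
(i) If $X$ is a barrier, some vertex of $X$ is adjacent to three different components of $\cG-X$. Otherwise, after merging parallel edges in the plane, the contracted toric graph would have at most as many edges as vertices, whereas its first Betti number is at least $2$. Consequently, an admissible graph is not essentially bipartite if the neighbours of each vertex induce a subgraph with at most two components. This covers triangulations, and cubic graphs in which each vertex lies on a triangle, such as Fisher graphs.

(ii) In the hexagonal lattice, replace each black vertex by a triangle, and give all edges the weight $1$. The resulting graph is admissible and not bipartite. The white vertices form a barrier, and $P=|1+z+w|^2$ up to the signs of $z$ and $w$. This polynomial has two non-real zeros.
\end{examples}

\subsection{The sign of the Pfaffians}\label{sub:sign}

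The barrier found above may have a larger period than $G$. The next lemma controls this period when it matters.

\begin{lemma}\label{lem:sign}
If $P$ has a double node or non-real zeros, then $\cG$ has a $\Z^2$-invariant barrier. If $P$ has non-real zeros, then $\sigma(G)<0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:zeros}, the zero set is of the form $\{\pm\theta\}$. Proposition~\ref{prop:flux} gives a non-zero $f=\re F$ with $F\in W_\theta$ and $J(f)=0$. Let $\Sigma$ be any plateau and $x\in\Z^2$. By Proposition~\ref{prop:barrier}, the unbounded connected set $\Sigma+x$ meets $\Sigma$, so they share a face. If the support of the corresponding solution is $\Z^2$-invariant, it follows that $\Sigma+x=\Sigma$, and the barrier is $\Z^2$-invariant.

If $\theta$ is real, the members of the family of Lemma~\ref{lem:family} are $\pm f$, whose support is $\Z^2$-invariant. If $\theta$ is not real, we use instead the family with $\Omega=S^1$, $\lambda(x)=e^{i\theta\cdot x}$ and $f_\omega=\re(\omega F)$. By the proof of Lemma~\ref{lem:family}, it has potentials $h_\omega=h'+\re(\omega^2h'')$, with $h'$ invariant and $h''$ $2\theta$-periodic.

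In the proof of Lemma~\ref{lem:plateau}, $Y$ is then $S^1$ or a point. If $Y=S^1$, the support is invariant under $L_0=\Z^2$, as desired. If $Y=\{\omega\}$, pick $x$ with $\lambda(x)^2\neq1$ and a face $\varphi$ such that $\varphi$ and $\varphi+x$ lie in $\Sigma$. The function $\omega'\mapsto h_{\omega'}(\varphi)$ is minimal at $\omega$ and at $\lambda(x)\omega$, which have different squares. It is therefore constant. So $Y_\varphi=S^1$, contradicting the choice of $Y$.

For the second statement, apply Lemma~\ref{lem:contract}; we are in case (H1). Exchanging $z$ and $w$ if necessary, assume that the zeros have $w\notin\R$. For $w=\pm1$, the real Laurent polynomial $Q(\cdot,w)$ does not vanish on $S^1$, and $Q(1,w)Q(-1,w)$ is negative exactly when its winding number is odd. The annulus $\{|z|=|w|=1,\ \im w>0\}$ contains one zero of $Q$, of local degree $\pm1$. Hence the two winding numbers differ by $1$, and $\sigma(G)<0$.
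\end{proof}

\section{Characteristic polynomials on the Klein bottle}\label{sec:Klein}

From now on, $\G\subset\K$ is an admissible weighted graph and $P$ is the polynomial of $\widetilde\G\subset\T^2$. We first recall what we need from \cite{Cim}, and then show that the list in Theorem~\ref{thm:Klein} is exhaustive.

\subsection{The exact formulas}

We follow the conventions of \cite[Section~2]{Cim}. The Klein bottle is cut open along curves $a$ and $b$, with $\pi_1(\K)=\langle a,b\mid aba^{-1}b\rangle$, and $a'$ is the one-sided curve through the middle of the fundamental domain. For $z\in\C^*$ and $w=\pm1$, an oriented edge $e$ contributes $\pm\nu_e\,i^{e\cdot a+e\cdot a'}z^{e\cdot b}w^{e\cdot a}$ to the Kasteleyn matrix $A(z,w)$, and $R=\det A$. We have $A(z,w)^T=-A(z^{-1},w)$. The following facts are proved in \cite{Cim}.

\begin{enumerate}[(K1)]
\item \cite[Remarks~2.4, Proposition~2.10]{Cim} The polynomial $R(iz,w)$ has real coefficients, so that $R(z,w)=T_w(i(z+z^{-1}))$ for a real polynomial $T_w$. Moreover $P(z,w)=P(z,w^{-1})$, and $P(z^2,w)=|R(z,w)|^2$ for $|z|=1$ and $w=\pm1$.
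\item \cite[Proposition~2.6]{Cim} $Z(\G)=|\im\Pf A(1,1)|+|\re\Pf A(1,-1)|$.
\item \cite[Theorem~3.3, Remark~3.12]{Cim} Let $n$ be odd, and set
\[
\Phi_w=\prod_{z^n=1}R(z,w)\,,\qquad P_{mn}(1,\xi)=\prod_{z^n=1}\prod_{w^m=\xi}P(z,w)\,.
\]
The squares of the two Pfaffians in (K2) for $\G_{mn}$ are, in some order, numbers $\Delta_1,\Delta_{-1}$ with $|\Delta_\xi|^2=P_{mn}(1,\xi)$. Up to factors that are values of $P$ on the unit torus, $(\Delta_1,\Delta_{-1})$ equals $(\Phi_1,\overline{\Phi_{-1}})$ for $m$ odd and $(\Phi_1\overline{\Phi_{-1}},1)$ for $m$ even.
\item \cite[proof of Lemma~3.11]{Cim} $P(1,w)$ is the determinant of the Kasteleyn matrix of $\G$ twisted by the representation $a\mapsto\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $b\mapsto\left(\begin{smallmatrix}w&0\\0&w^{-1}\end{smallmatrix}\right)$.
\end{enumerate}

Positivity of the weights turns (K2) into a formula that does not distinguish between the two Pfaffians.

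\begin{lemma}\label{lem:max}
For $n$ odd, $Z_{mn}=\max_{\xi=\pm1}|\re\Delta_\xi^{1/2}|+\max_{\xi=\pm1}|\im\Delta_\xi^{1/2}|$.
\end{lemma}

\begin{proof}
By (K2), the left-hand side is at most the right-hand side. In both Pfaffians, a matching contributes its weight times $\pm1$ or $\pm i$, according to the parity of its number of crossings with the curves $a,a'$ of $\G_{mn}$. So the first maximum is at most the total weight of the matchings of one parity, and the second is at most that of the others.
\end{proof}

\subsection{The location of the zeros}

\begin{proposition}\label{prop:loc}
The zeros of $P$ are as in one of the cases (1)--(8) of Theorem~\ref{thm:Klein}, and as in (1) or (2) if $\G$ is not essentially bipartite. In cases (2)--(6), the number $\mu$ is well defined. If $P$ has non-real zeros, then $\varepsilon=-1$.
\end{proposition}

\begin{proof}
The polynomial $P$ is invariant under $z\mapsto z^{-1}$ and under $w\mapsto w^{-1}$, and has at most two zeros. So every zero has $z=\pm1$ or $w=\pm1$, and is fixed by one of these reflections. Hence the quadratic form attached to a node or double node is diagonal, and $\mu$ is well defined by Theorem~\ref{thm:zeros}. Likewise, the degenerate direction of a tacnode is a coordinate axis.

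If $P(1,w_0)=0$ with $w_0=\pm1$, the even function $t\mapsto R(e^{it},w_0)$ vanishes at $0$, so $P(e^{2it},w_0)=O(t^4)$. Thus real nodes, and tacnodes that are non-degenerate in the $z$-direction, have $z=-1$.

It remains to study non-real zeros. If there are any, then $P$ does not vanish at the real points. So $R(1,1)\neq0$, the graph $\G$ has a perfect matching, and we can determine signs at the corresponding trivial weights. Note that $|R(1,w)|=|\Pf A(1,w)|^2$ is a polynomial in the weights. At the trivial weights, $R(z,w)$ is a constant equal to $\pm1$.

Suppose that the zeros are $(1,e^{\pm is_0})$ with $0<s_0<\pi$. For $w=e^{is}$, the representation in (K4) is conjugate to the orthogonal one sending $a$ to a reflection and $b$ to the rotation by $s$. For this representation the twisted matrix is skew-symmetric. Its Pfaffian $p(s)$ is analytic in $s$ and polynomial in the weights, and $p(s)^2=P(1,e^{is})\ge0$. By (K1), we have $p(0)=c\,|R(1,1)|$ and $p(\pi)=c'|R(1,-1)|$ with constant signs $c,c'$. At the trivial weights $p^2\equiv1$, so $p$ is constant and $c=c'$. But for the given weights, the real function $p$ has exactly one zero in $[0,\pi]$, and it is simple. This contradicts $p(0)p(\pi)>0$. So we are in case (3) or (4).

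Finally, $R(i,w)=T_w(0)$ is real. By (K1), the Pfaffians of $\widetilde\G$ at $(-1,w)$ and $(1,w)$ have squares $R(i,w)^2$ and $|R(1,w)|^2$. Evaluating at the trivial weights, we get
\[
\sigma(\widetilde\G)=R(i,1)\,R(i,-1)\,|R(1,1)|\,|R(1,-1)|\,.
\]
By Lemma~\ref{lem:sign} this number is negative, so $\varepsilon=-1$.
\end{proof}

\section{On the asymptotics of the partition function}\label{sec:as}

We begin with the torus, where Theorem~\ref{thm:zeros} combines directly with \cite{KSW}. For the Klein bottle, Lemma~\ref{lem:max} reduces the problem to the moduli and arguments of $\Delta_{\pm1}$. These are computed in Sections~\ref{sub:mod} and~\ref{sub:arg}.

\subsection{The work of Kenyon, Sun and Wilson}

Let $L$ tend to infinity while remaining \emph{well shaped}: it has a basis whose vectors have length comparable to $[\Z^2:L]^{1/2}$. Let $P$ be a non-negative analytic function on the unit torus whose zeros are nodes, and define $P_L$ by \eqref{eq:prod}. Let $(\zeta_j,\xi_j)$ be the images of the nodes under restriction to $L$, and let $\tau_j$ be the conformal shape of $L$ determined by the Hessian at the $j$-th node \cite[Section~1.3]{KSW}. Theorem~1 of \cite{KSW} states that
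\begin{equation}\label{eq:KSW}
P_L(\zeta,\xi)^{1/2}=e^{[\Z^2:L]\ff+o(1)}\prod_j\Xi(\zeta/\zeta_j,\xi/\xi_j\,|\,\tau_j)
\end{equation}
as long as the points $(\zeta/\zeta_j,\xi/\xi_j)$ stay away from $(1,1)$, where
\[
\Xi(-e^{2\pi i\phi},-e^{2\pi i\psi}\,|\,\tau)=\big|\vartheta_{00}(\phi\tau-\psi|\tau)\,e^{\pi i\tau\phi^2}/\eta(\tau)\big|\,.
\]
Note that $\Xi(1,1|\tau)=0$. For $L=n\Z\times m\Z$ and a node $(z_j,w_j)$ with Hessian proportional to $\mu^2r^2+s^2$, we have $(\zeta_j,\xi_j)=(z_j^n,w_j^m)$ and $\tau_j=i\mu m/n$.

\begin{corollary}\label{cor:torus}
Let $G\subset\T^2$ be admissible, and suppose that $P$ has no tacnode, as is automatic if $G$ is not essentially bipartite. Then $\log Z(G_L)=[\Z^2:L]\ff+\log\FSC+o(1)$. If $P$ has no zero, then $\FSC=1$ for $\sigma(G)>0$ and $\FSC=2$ for $\sigma(G)<0$. Otherwise
\[
\FSC=\frac12\sum_{\zeta,\xi=\pm1}\prod_j\Xi(\zeta/\zeta_j,\xi/\xi_j\,|\,\tau_L)\,,
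\]
where all nodes give the same shape $\tau_L$, and a double node counts as two nodes.
\end{corollary}

\begin{proof}
If $P$ has a double node or non-real zeros, Lemmas~\ref{lem:sign} and~\ref{lem:contract} reduce the statement to the bipartite case, which is \cite[Theorem~2(b),(c)]{KSW}.

In the other cases, consider the four numbers $Z-2Z_\alpha$ for $G_L$. Their absolute values are the $P_L(\pm1,\pm1)^{1/2}$, their sum is $2Z$, and any two of them have a non-negative sum. If $P$ has real nodes, one of these numbers vanishes. The others are then non-negative, and \eqref{eq:KSW} gives the result.

If $P$ has no zero, all four have absolute value $e^{[\Z^2:L]\ff+o(1)}$, and at most one is negative. By \eqref{eq:sigma}, we get $\FSC=1$ if $\sigma(G_L)>0$ and $\FSC=2$ otherwise. Now \eqref{eq:prod} and evaluation at the trivial weights give $\sigma(G_L)=\sigma(G)\prod P(\theta)$. Here the product contains one point from each non-real pair $\pm\theta$ restricting to a real character of $L$. So $\sigma(G_L)$ and $\sigma(G)$ have the same sign.
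\end{proof}

The value $2$, which is missing from \cite[Theorem~2]{KSW}, was first found for the triangular lattice in \cite{BEP}.

\subsection{The moduli}\label{sub:mod}

We return to $\G\subset\K$, with $m,n$ as in Theorem~\ref{thm:Klein}, and put
\[
\Theta_\xi=|\Delta_\xi|^{1/2}e^{-mn\ff/2}=P_{mn}(1,\xi)^{1/4}e^{-mn\ff/2}\qquad(\xi=\pm1)\,.
\]
We will use the identity
\begin{equation}\label{eq:cosh}
\prod_{u^k=\pm1}(2\cosh\kappa-u-u^{-1})=e^{k\kappa}(1\mp e^{-k\kappa})^2\,.
\end{equation}

\begin{lemma}\label{lem:nodes}
In cases (1)--(6), let $(z_j,w_j)$ be the zeros of $P$, a double node being listed twice. Then
\[
\Theta_\xi=(1+o(1))\prod_j\Xi(z_j^{-n},\xi w_j^{-m}\,|\,\tau)^{1/2}
\]
whenever the points $(z_j^{-n},\xi w_j^{-m})$ stay away from $(1,1)$. In case (4), we also have $\Theta_{w_0^m}\le(1+o(1))\,\Theta_{-w_0^m}$.
\end{lemma}

\begin{proof}
Let $P_j(z,w)=\mu^2(2-z/z_j-z_j/z)+(2-w/w_j-w_j/w)$ and $g=\log(P/\prod_jP_j)$. Near a zero, the leading terms of $P$ and $\prod_jP_j$ are proportional. So $g$ is a smooth function of the polar coordinates $(\varrho,t)$ centred there, and is constant for $\varrho=0$. Thus $g$ is continuous, and $g$ minus this constant has derivatives of order $l$ bounded by $O(\varrho^{1-l})$ for $0\le l\le4$.

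In a smooth dyadic decomposition, the piece at scale $\varrho$ has Fourier coefficients $O(\varrho^3\min(1,(\varrho|k|)^{-4}))$. Summing over the scales gives $\hat g(k)=O(|k|^{-3})$. By Poisson summation, the sum of $g$ over $\{z^n=1,\,w^m=\xi\}$ equals $mn\,\hat g(0)+O(1/n)$. Therefore
\[
P_{mn}(1,\xi)=e^{mn\hat g(0)+o(1)}\prod_j(P_j)_{mn}(1,\xi)\,.
\]
The first claim follows from \eqref{eq:KSW} applied to each $P_j$. In case (4), applying \eqref{eq:cosh} in the variable $w/w_0$ shows that $(P_j)_{mn}(1,w_0^m)\le(P_j)_{mn}(1,-w_0^m)$, which gives the second claim.
\end{proof}

\begin{lemma}\label{lem:tac}
In case (7), $\log\Theta_{\pm1}=C_\gamma m/\sqrt n+o(1)$. In case (8), $\log\Theta_{-w_0^m}=C_\gamma n/\sqrt m+o(1)$ and $\Theta_{w_0^m}\le1+o(1)$.
\end{lemma}

\begin{proof}
Consider case (7), in the coordinates $(-e^{ir},w_0e^{is})$. As $P$ is even in $r$, it is an analytic function of $2-2\cos r$ and $s$, whose derivative in the first variable is $\alpha>0$ at the zero. Locally, it is therefore a positive analytic function times $2-2\cos r+g(s)$, where $g(s)=\gamma^2s^4+O(s^6)$ is analytic and even. Write $g=2\cosh\kappa-2$, with $\kappa(s)=\gamma s^2+O(s^4)$ analytic. Extend $\kappa$ to a smooth function on the circle, positive for $s\neq0$. Then $P/(2\cosh\kappa(s)-2\cos r)$ is smooth and positive on the whole torus.

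Riemann sums of smooth periodic functions converge faster than any power. Since $n$ is odd, the product defining $P_{mn}$ is over $e^{inr}=-1$, and \eqref{eq:cosh} gives
\[
\log P_{mn}(1,\xi)=2mn\,\ff+2\sum_s g_n(s)+o(1)\,,\qquad g_n=\log(1+e^{-n\kappa})\,,
\]
where $s$ runs over $m$ equally spaced points of the circle. This sum differs from $\frac m{2\pi}\int g_n$ by $O(m^{-1}\int|g_n''|)=O(\sqrt n/m)$. Moreover,
\[
\int g_n=\int_\R\log(1+e^{-n\gamma s^2})\,ds+O(n^{-3/2})=\sqrt{\frac\pi{n\gamma}}\sum_{j\ge1}\frac{(-1)^{j+1}}{j^{3/2}}+O(n^{-3/2})\,.
\]
This proves the first claim.

In case (8), exchange the roles of the two variables. For $\xi=-w_0^m$ the computation is the same. For $\xi=w_0^m$, the terms $\log(1+e^{-m\kappa})$ are replaced by $\log(1-e^{-m\kappa})\le0$.
\end{proof}

\subsection{The arguments}\label{sub:arg}

For $|z|=1$, the variable $y=i(z+z^{-1})$ runs over the segment $[-2i,2i]$. Since $T_w$ is real and non-zero, we can write
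\[
T_w(y)=c_w\,y^{k_w}\,U_w(y)\prod_{j=1}^{\ell_w}(1+y^2/a_j^2)\,,
\]
where $c_w\in\R^*$, $0<a_j\le2$, and $U_w$ is a real polynomial with $U_w(0)=1$ and no zero on this segment. If $k_1+k_{-1}$ is even, then $\varepsilon=\sgn(c_1c_{-1})\,i^{k_1-k_{-1}}\in\{\pm1\}$.

\begin{lemma}\label{lem:arg}
For $n$ odd with $\Phi_w\ne0$, we have $\sgn\Phi_w=\sgn(c_w)\,i^{nk_w}(-1)^{\ell_w}+o(1)$.
\end{lemma}

\begin{proof}
As $z$ runs over the $n$-th roots of unity, $y$ takes the value $2i$ once and each of its other values twice. The factors $y/i$ and $1+y^2/a_j^2$ are real, so their products have the signs of their values at $2i$, namely $2$ and $1-4/a_j^2\le0$.

On the segment, $U_w$ has a logarithm vanishing at $0$, and its imaginary part is odd in $y$. Hence $t\mapsto\im\log U_w(2i\cos t)$ is analytic and periodic, with mean zero. Its sum over the points $2\pi j/n$ therefore tends to $0$.
\end{proof}

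Combining this with (K3) and $P\ge0$, we obtain two rules for the non-zero $\Delta_\xi$.
\begin{itemize}
\item The number $\sgn\Delta_\xi$ is asymptotically real or asymptotically imaginary, according as the sum of the $k_w$ over those $w\in\{\pm1\}$ with $w^m=\xi$ is even or odd.
\item If $k_1+k_{-1}$ is even, then $\sgn(\Delta_1\Delta_{-1})\to\varepsilon(-1)^{\ell_1+\ell_{-1}}$.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm:Klein}}

The list is exhaustive by Proposition~\ref{prop:loc}. Below, ``real'' and ``imaginary'' are meant asymptotically. By Lemma~\ref{lem:max}, up to a factor $1+o(1)$, the quantity $Z_{mn}e^{-mn\ff/2}$ equals
\begin{equation}\label{eq:rules}
\begin{cases}
\max(\Theta_1,\Theta_{-1})&\text{if $\Delta_{\pm1}$ are real, of the same sign,}\\
\Theta_1+\Theta_{-1}&\text{if $\Delta_{\pm1}$ are real, of opposite signs,}\\
\Theta_{-\xi}+\Theta_\xi/\sqrt2&\text{if $\Delta_\xi$ is imaginary, $\Delta_{-\xi}$ is real, and $\Theta_\xi\le(1+o(1))\Theta_{-\xi}$,}\\
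\sqrt2\max(\Theta_1,\Theta_{-1})&\text{if $\Delta_{\pm1}$ are imaginary.}
\end{cases}
\end{equation}
The integers $k_w,\ell_w$ are read off from $|T_w(2i\cos t)|^2=P(e^{2it},w)$; those not mentioned below are zero. The $\Theta_\xi$ are given by Lemmas~\ref{lem:nodes} and~\ref{lem:tac}. We omit $\tau$ from the notation, and use $\Xi(-1,-1)=\vartheta_{00}/\eta$ and $\Xi(-1,1)=\vartheta_{01}/\eta\le\vartheta_{00}/\eta$. For a real zero $(z_0,w_0)$, and in case (4), we put $\xi_0=w_0^m$.

\smallskip
(1) We have $\Theta_{\pm1}\to1$, and the $\Delta_{\pm1}$ are real with product of sign $\varepsilon$.

(2) Here $k_{w_0}=1$, so $\Delta_{\xi_0}$ is imaginary and $\Delta_{-\xi_0}$ is real. Also $\Theta_{\xi_0}\sim(\vartheta_{01}/\eta)^{1/2}$ and $\Theta_{-\xi_0}\sim(\vartheta_{00}/\eta)^{1/2}$. The third line of \eqref{eq:rules} applies.

(3) The $\Delta_{\pm1}$ are real, and have opposite signs since $\varepsilon=-1$ by Proposition~\ref{prop:loc}. Moreover, $\Theta_1\sim\vartheta_{01}(m\psi|\tau)/\eta$ and $\Theta_{-1}\sim\vartheta_{00}(m\psi|\tau)/\eta$.

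(4) Here $\ell_{w_0}=1$. For a double node, $\Delta_{\xi_0}=0$ and $\Delta_{-\xi_0}$ is real. For non-real nodes, $\varepsilon=-1$, so the $\Delta_{\pm1}$ are real and of the same sign, unless $\Delta_{\xi_0}=0$. By the last claim of Lemma~\ref{lem:nodes}, the answer is in each case
\[
\Theta_{-\xi_0}\sim\Xi(-e^{2\pi in\phi},-1)=\frac1\eta\sum_{j\in\Z}e^{\pi i\tau(j+n\phi)^2}.
\]

(5) Here $k_1=k_{-1}=1$. For $m$ odd, the $\Delta_{\pm1}$ are imaginary and $\Theta_{\pm1}\sim(\vartheta_{00}\vartheta_{01})^{1/2}/\eta$. For $m$ even, they are real with product of sign $\varepsilon$, while $\Theta_1\sim\vartheta_{01}/\eta$ and $\Theta_{-1}\sim\vartheta_{00}/\eta$.

(6) Here $k_{w_0}=2$. The $\Delta_{\pm1}$ are real with product of sign $\varepsilon$, while $\Theta_{\xi_0}\sim\vartheta_{01}/\eta$ and $\Theta_{-\xi_0}\sim\vartheta_{00}/\eta$.

(7) Here $k_{w_0}=1$, and the third line of \eqref{eq:rules} applies with $\Theta_1\sim\Theta_{-1}\sim\exp(C_\gamma m/\sqrt n)$.

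(8) Whatever the values of $k_{w_0}$ and $\ell_{w_0}$, the number $\Delta_{-\xi_0}$ is real, and $\Theta_{\xi_0}=o(\Theta_{-\xi_0})$. Lemma~\ref{lem:max} gives the answer $\Theta_{-\xi_0}\sim\exp(C_\gamma n/\sqrt m)$. \qed

\subsection{Examples and remarks}

Cases (1), (2), (3), (5) and (6) are realised by the examples in \cite[Section~4]{Cim}. The hexagonal lattice provides the other three.

\begin{example}\label{ex:hex}
Let $\G$ have two vertices joined by an edge of weight $y$, each carrying a one-sided loop of weight $x$, with one loop running along $a$ and the other along $a'$. Its lift is the hexagonal lattice, and the glide reflections exchange the two colours. So $\G$ is not bipartite, but it is essentially bipartite. Up to replacing $w$ by $-w$, the determinants of size $2$ for $\G$ and for the bipartite graph $\widetilde\G$ give
\[
R(z,w)=y^2+wx^2(z-z^{-1})^2\,,\qquad P(z,w)=|y^2+wx^2(z+z^{-1}-2)|^2
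\]
on the unit torus. For $y<2x$, the zeros are the two nodes $(e^{\pm ir},1)$ with $2-2\cos r=y^2/x^2$. They are not of the form $(-1,w_0)$, which disproves the conjecture of \cite[Section~4.1]{Cim}. For uniform weights, we get $r=\pi/3$ and
\[
\FSC=\frac1{\eta(\tau)}\sum_{j\in\Z}e^{\pi i\tau(j+n/3)^2}\,,\qquad\tau=i\sqrt3\,\frac mn\,.
\]
For $y=2x$, we are in case (8) with $\gamma=1/4$.
\end{example}

\begin{example}
For the bipartite hexagonal lattice of \cite[Example~4.11]{Cim}, we have $P=|Q|^2$ with $Q=\nu_1^2+\nu_3^2+\nu_1\nu_3(w+w^{-1})+\nu_2^2z$. The weights $\nu_2=\nu_1+\nu_3$, which are not treated there, give case (7) with $\gamma=\nu_1\nu_3/\nu_2^2$.
\end{example}

\begin{remarks}\label{rem:final}
(i) An edge lying in no periodic perfect matching contributes to none of the $Z_{mn}$, and can be erased. Suppose that what remains of the lift has a component invariant under a lattice of rank $2$. By planarity, this component is unique and all the others are finite. It is admissible, and the finite components only multiply $Z_{mn}$ by the $mn$-th power of a constant. If there is no such component, each component lies in a strip, and the model is a product of independent one-dimensional ones.

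(ii) Theorem~\ref{thm:Klein} also covers the more general fundamental domains proposed in \cite[Section~1.5]{Cim}, which correspond to the subgroups $\langle a^nb^p,b^m\rangle$ of $\pi_1(\K)$ with $n$ odd. Conjugation by $b$ changes $p$ by $2$, and $a^nb=(ab)^n$. So each of these covers is $\G_{mn}$ for one of the two systems of generators $(a,b)$ and $(ab,b)$, and no further corrections arise.
\end{remarks}

\end{document}
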